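\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\p}{\partial}
\newcommand{\sC}{{\mathcal C}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\BP}{{\mathbb P}}
\newcommand{\fs}{{\mathfrak s}}
\newcommand{\fv}{{\mathfrak v}}
\newcommand{\rd}{{\rm d}}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\Univ}{{\rm Univ}}

\title[Target rigidity for Fano manifolds]{Target rigidity for Fano manifolds of Picard number 1}
\author{Claude}
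\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Hwang's conjecture that every deformation of a surjective holomorphic map onto a Fano manifold of Picard number 1, different from projective space, comes from automorphisms of the target. Hwang and Mok proved this when the variety of minimal rational tangents is non-linear or finite. In the remaining case, the manifold is covered by a web of projective spaces. We show that a counterexample would give surfaces in a finite cover with an absolute parallelism in which minimal rational curves are straight lines, and that the behavior of these lines at infinity is impossible in a smooth target. As an application, a surjective morphism onto such a manifold is equivariant under any connected algebraic group acting on the source.
\end{abstract}

\maketitle

\section{Introduction}\label{s.introduction}

We work over the complex numbers and study the following property of a projective manifold $X$. Write $\Aut_o(X)$ for the identity component of its automorphism group and $\Delta$ for the unit disc.

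\begin{definition}\label{d.TR}
We say that $X$ is {\em target rigid} if, for every irreducible normal compact complex space $Y$ and every holomorphic family of surjective holomorphic maps $\{f_t: Y \to X \mid t \in \Delta\}$, there is a holomorphic family $\{g_t \in \Aut_o(X) \mid t \in \Delta\}$ such that $f_t = g_t \circ f_0$.
\end{definition}

The derivative of $f_t$ in $t$ is a section of $f_t^*TX$. This leads to an infinitesimal version of the property.

\begin{definition}\label{d.descent}
We say that $X$ has {\em the descent property} if
$$H^0(Y, f^*TX) = f^*H^0(X, TX)$$
for every surjective holomorphic map $f: Y \to X$ from an irreducible normal compact complex space.
\end{definition}

The descent property implies target rigidity (see Section \ref{s.proof}). Hwang, Kebekus and Peternell \cite{HKP} showed that simply connected projective manifolds which are not uniruled are target rigid. Uniruled varieties can behave differently.

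\begin{example}\label{e.Pn}
The surjective endomorphisms of $\BP^n$ form families of arbitrarily large dimension, so $\BP^n$ is not target rigid. The endomorphisms of $\BP^2$ induce equally large families of endomorphisms of the symmetric square of $\BP^2$, which is a singular Fano variety of Picard number 1.
\end{example}

The following conjecture, stated in \cite{Hw07}, predicts that there are no other smooth examples among Fano varieties of Picard number 1.

\begin{conjecture}\label{c.TR}
A Fano manifold of Picard number 1 different from projective space is target rigid.
\end{conjecture}

The known cases are formulated in terms of rational curves.

\begin{definition}\label{d.VMRT}
Let $X$ be a Fano manifold. An irreducible component $\sK$ of the normalized space of rational curves on $X$, with universal family $\sK \leftarrow \Univ \to X$, is a {\em minimal rational component} if the fiber $\sK_x \subset \Univ$ over a general point $x \in X$ is nonempty and projective. Such a component always exists. The closure $\sC_x \subset \BP T_xX$ of the set of tangent directions at $x$ of the members of $\sK_x$ is the {\em variety of minimal rational tangents}. It is {\em linear} if all of its irreducible components are linear subspaces.
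\end{definition}

In the next theorem, (i) is due to Hwang and Mok \cite{HM01}, \cite{HM04}, as is (ii) \cite{HM03}, and (iii) is due to Hwang \cite{Hw07}.

\begin{theorem}\label{t.known}
Conjecture \ref{c.TR} holds for $X$ in each of the following cases.
\begin{itemize}
\item[(i)] For some $\sK$, the variety $\sC_x$ at a general point is not linear.
\item[(ii)] For some $\sK$, the variety $\sC_x$ at a general point is finite.
\item[(iii)] The fourth Betti number of $X$ is $1$.
\end{itemize}
\end{theorem}

This leaves the case where $\sC_x$ is linear of positive dimension. It does occur, for instance on the varieties of reductions of Iliev and Manivel \cite{IM}. Hwang \cite{Hw09} treated this case under an additional condition involving a branch divisor attached to $\sK$. To our knowledge, the general case has remained open. For example, in their recent work on contact Fano manifolds, Hu, Liu and Wan \cite{HLW} establish the non-linearity of $\sC_x$ before they apply descent.

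Our main result removes all conditions on the rational curves.

\begin{theorem}\label{t.main}
A Fano manifold of Picard number 1 different from projective space has the descent property. In particular, Conjecture \ref{c.TR} is true.
\end{theorem}

This determines the spaces of surjective morphisms onto such a manifold.

\begin{corollary}\label{c.Hom}
Let $X$ be as in Theorem \ref{t.main} and let $f: Y \to X$ be a surjective morphism from a normal projective variety.
\begin{itemize}
\item[(i)] The map $g \mapsto g \circ f$ is an isomorphism from $\Aut_o(X)$ onto the connected component of the scheme ${\rm Hom}(Y,X)$ containing $f$.
\item[(ii)] If a connected algebraic group acts on $Y$, then it has a unique action on $X$ for which $f$ is equivariant.
\end{itemize}
\end{corollary}

Thus a Fano manifold of Picard number 1 which is the image of an almost homogeneous (resp.\ spherical) normal projective variety is itself almost homogeneous (resp.\ spherical). If $Y$ is rational homogeneous of Picard number 1, then (ii) forces $f$ to be \'etale, hence an isomorphism. This recovers the solution of Lazarsfeld's problem in \cite{HM99}.

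The proof has a point of resemblance with Hwang's work \cite{Hw24} on the formal principle. There, a formal equivalence of rational curves is shown to preserve a differential system defined by their deformations, and it is then controlled through an absolute parallelism attached to the system. We treat a section of $f^*TX$ as a multi-valued infinitesimal equivalence. When $\sC_x$ is linear, the differential system is a web of projective spaces. The Cartan connections used in \cite{Hw24} are not available for this system, and we obtain the parallelism from the monodromy of the web. Assuming that descent fails, we proceed in three steps.
\begin{itemize}
\item[({\bf A.P.})] On a suitable Galois cover of $X$, the sections of $f^*TX$ tangent to the foliations of the web are commuting holomorphic vector fields. They give an absolute parallelism on a family of surfaces (Section \ref{s.AP}).
\item[({\bf L.})] In at least three directions, the straight lines of this parallelism are lifts of minimal rational curves (Section \ref{s.lines}).
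\item[({\bf D.})] The straight lines in any other direction have more deformations fixing their point at infinity than their degree allows (Section \ref{s.proof}).
\end{itemize}

Several ingredients come from earlier work on the conjecture. That a section of $f^*TX$ is constant in the trivial normal directions of a minimal rational curve is a basic tool in \cite{HM03} and \cite{Hw07}. The structure of the web is due to Araujo \cite{Ar} and Hwang \cite{Hw07}. The use of logarithmic vector fields on the leaves goes back to \cite{Hw09}, and the second step in the proof of Proposition \ref{p.lines} is close to the logarithmic rigidity result of that paper.

\section{Galois covers and minimal rational curves}\label{s.covers}

In this section, we reduce the problem to manifolds covered by a web of projective spaces. From now on, $X$ is a Fano manifold of Picard number 1 and dimension $n$. Thus $X$ is simply connected and every nonzero effective divisor on $X$ is ample. A point of a variety is {\em general} if it lies in a suitable dense Zariski-open subset.

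\begin{definition}\label{d.cover}
A {\em Galois cover} is a finite surjective morphism $f: Y \to X$ from a normal variety such that the extension $\C(Y)/\C(X)$ is Galois. Denote by $G$ its group and by $B \subset X$ its reduced branch divisor. By purity, $f$ is \'etale over $X \setminus B$.
\begin{itemize}
\item[(i)] Put $\fs := H^0(Y, f^*TX)$. The group $G$ acts on $\fs$ by $(g\sigma)(y) = \sigma(g^{-1}y)$, and $\fs^G = f^*H^0(X,TX)$. Since $f^*TX = TY$ over $X \setminus B$, we regard the elements of $\fs$ as rational vector fields on $Y$.
\item[(ii)] The {\em inertia group} $I_D \subset G$ of a prime divisor $D \subset Y$ consists of the elements fixing $D$ pointwise. It is cyclic, and its order $m$ is the {\em ramification index} over $f(D)$. If $m \geq 2$, then $D$ is a {\em ramification divisor}. At a general point of $D$, there are local coordinates $(s,u_2,\ldots,u_n)$ in which $D = \{s=0\}$, the map $f$ is $(s^m,u_2,\ldots,u_n)$, and $I_D$ multiplies $s$ by the $m$-th roots of unity.
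\item[(iii)] In these coordinates, write $\sigma \in \fs$ as
\begin{equation}\label{e.log}
\sigma = b_1\, s\frac{\p}{\p s} + \sum_{l=2}^n b_l \frac{\p}{\p u_l}.
\end{equation}
The functions $b_2, \ldots, b_n$ are holomorphic, while $b_1$ may have a pole along $D$. We say that $\sigma$ is {\em logarithmic} along $D$ if $b_1$ is holomorphic too.
\end{itemize}
\end{definition}

\begin{lemma}\label{l.inertia}
\begin{itemize}
\item[(i)] The group of a Galois cover is generated by its inertia groups.
\item[(ii)] If $g \in I_D$ and $\sigma \in \fs$, then the section $g\sigma - \sigma$ vanishes on $D$.
\item[(iii)] If $X$ does not have the descent property, then there is a Galois cover with a nonzero element of $\fs$ vanishing on a prime divisor. We can choose it so that $\C(Y)$ contains any given finite extension of $\C(X)$.
\end{itemize}
\end{lemma}

\begin{proof}
The quotient of $Y$ by the subgroup generated by the inertia groups is \'etale over $X$ by purity. As $X$ is simply connected, this gives (i). Part (ii) is clear.

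For (iii), take a section of the pull-back of $TX$ that does not descend. By the projection formula, it comes from the Stein factorization, which is finite over $X$ and hence projective. Its pull-back $\sigma$ to any Galois cover dominating the Stein factorization is not $G$-invariant. By (i), we have $g\sigma - \sigma \neq 0$ for an element $g$ of some inertia group. Now apply (ii).
\end{proof}

We recall the basic facts on minimal rational curves. For (i), see Section 1 of \cite{Hw01}. In (ii), finiteness is proved in \cite{Ke} and birationality in \cite{HM04}.

\begin{theorem}\label{t.tangent}
Let $\sK$ be a minimal rational component and let $x \in X$ be general. Then $\sK_x$ is smooth, of pure dimension $p$ say, and the following hold.
\begin{itemize}
\item[(i)] The curves $c: \BP^1 \to X$ with $c^*TX \cong \sO(2) \oplus \sO(1)^{p} \oplus \sO^{n-1-p}$ form a dense open subset $\sK^o \subset \sK$, whose universal family $\Univ^o$ is smooth over $X$. For a general member $c$ of any component of $\sK_x$, the fiber at $x$ of the positive part $\sO(2) \oplus \sO(1)^p$ is the affine tangent space of $\sC_x$ at the tangent direction of $c$.
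\item[(ii)] The tangent map $\sK_x \to \sC_x$ is a finite birational morphism.
\end{itemize}
\end{theorem}

The next proposition is the infinitesimal form of Theorem \ref{t.known} (i). We give a direct proof for completeness.

\begin{proposition}\label{p.linear}
If $X$ does not have the descent property, then $\sC_x$ is linear for general $x \in X$.
\end{proposition}

\begin{proof}
Take a Galois cover and $0 \neq \tau \in \fs$ vanishing on a prime divisor $D$. The fiber product $\Univ^o \times_X Y$ is smooth over $Y$, hence normal, and it is proper over $\sK^o$. Since $f(D)$ is ample, there is a connected component $W$ of this fiber product such that the inverse image of $D$ in $W$ surjects onto $\sK^o$. The Stein factorization of $W \to \sK^o$ is irreducible and finite over $\sK^o$. So the inverse image of $D$ meets every connected component of every fiber of $W \to \sK^o$. On such a component, lying over a curve $c$, the image of $\tau$ in the trivial quotient $\sO^{n-1-p}$ of $c^*TX$ is constant and has a zero. Thus it vanishes.

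Let $y \in Y$ be general and put $x = f(y)$. By Theorem \ref{t.tangent} (i), the nonzero vector $\tau(y)$ lies in the general affine tangent spaces of some component $\sC'$ of $\sC_x$. Hence $\sC'$ is a cone with vertex $[\tau(y)]$. If $p>0$, the line joining the vertex to a general point of $\sC'$ lifts to $\sK_x$ by Theorem \ref{t.tangent} (ii). The lift passes through one of the finitely many points $w \in \sK_x$ over the vertex, so the direction of the line at the vertex lies in the image of the $p$-dimensional space $T_w\sK_x$. It follows that $\sC'$ is contained in a linear subspace of dimension at most $p$. Therefore $\sC'$ is linear, as it trivially is when $p=0$. Since $\Univ$ is irreducible, monodromy permutes the components of $\sK_x$ transitively, and all components of $\sC_x$ are linear.
\end{proof}

\begin{definition}\label{d.web}
A {\em web of projective spaces} on $X$ is a diagram
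$$ M \stackrel{\rho}{\longleftarrow} U \stackrel{\mu}{\longrightarrow} X$$
of smooth irreducible quasi-projective varieties such that
\begin{itemize}
\item[(i)] $\rho$ is smooth and proper with fibers isomorphic to $\BP^k$, $k \geq 1$;
\item[(ii)] $\mu$ is \'etale; and
\item[(iii)] for general $x \in X$, the subspaces $\rd\mu({\rm Ker}\, \rd_u\rho) \subset T_xX$ for $u \in \mu^{-1}(x)$ are distinct.
\end{itemize}
\end{definition}

The following is Theorem 3.1 of \cite{Ar}; see also Section 2 of \cite{Hw07}.

\begin{theorem}\label{t.Araujo}
If $\sC_x$ is linear of dimension $p$ for general $x$, then $X$ has a web of projective spaces with $k = p+1$, such that the general members of $\sK$ are the images of the lines in the fibers of $\rho$.
\end{theorem}

Here $U$ is an open subset of the Stein factorization of the compactified universal family over $X$. The points of $\mu^{-1}(x)$ correspond to the components of $\sK_x$, so condition (iii) follows from Theorem \ref{t.tangent} (ii). The members of $\sK$ have anticanonical degree $k+1$, so the ramification divisor of $\mu$ has degree zero on the fibers of $\rho$ and is removed by shrinking $M$.

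\section{Absolute parallelism associated to a web of projective spaces}\label{s.AP}

In this section, we construct commuting vector fields from the web. Here and in the rest of the proof of Theorem \ref{t.main}, we assume that
\begin{equation}\label{e.assume}
X \not\cong \BP^n \mbox{ and $X$ does not have the descent property.}
\end{equation}
By Proposition \ref{p.linear} and Theorem \ref{t.Araujo}, we can fix a web $M \leftarrow U \to X$ of projective spaces. Let $d$ be the degree of $\mu$. Choose a Galois cover $f: Y \to X$ as in Lemma \ref{l.inertia} (iii) with $\C(U) \subset \C(Y)$.

\begin{definition}\label{d.Fi}
By Zariski's main theorem, $U$ is an open subset of the normalization $\overline{U}$ of $X$ in $\C(U)$. The $d$ embeddings of $\C(U)$ in $\C(Y)$ over $\C(X)$ give finite morphisms $\pi_1, \ldots, \pi_d: Y \to \overline{U}$. The group $G$ permutes the indices transitively by $\pi_{g(i)} = \pi_i \circ g^{-1}$.
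\begin{itemize}
\item[(i)] Put $Y_i := \pi_i^{-1}(U)$ and let $\rho_i := \rho \circ \pi_i: Y_i \to M$, a proper morphism. Since $\mu$ is \'etale, the bundle $F_i := \pi_i^* {\rm Ker}(\rd\rho)$ fits into an exact sequence
\begin{equation}\label{e.seq}
0 \longrightarrow F_i \longrightarrow f^*TX|_{Y_i} \longrightarrow \rho_i^*TM \longrightarrow 0.
\end{equation}
Where $f$ is \'etale, $F_i$ is the foliation by the fibers of $\rho_i$.
\item[(ii)] Let $\fv_i \subset \fs$ be the subspace of sections with values in $F_i$ on $Y_i$. Put $\fv := \fv_1 + \cdots + \fv_d$. We have $g\fv_i = \fv_{g(i)}$ for $g \in G$.
\item[(iii)] A prime divisor $D \subset Y$ is {\em $i$-horizontal} if $\rho_i(D \cap Y_i)$ is dense in $M$.
\end{itemize}
\end{definition}

Parts (i) and (ii) of the next lemma are known (see \cite{Hw07}). Part (iii) says that the elements of $\fs$ are infinitesimal equivalences of the web.

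\begin{lemma}\label{l.web}
\begin{itemize}
\item[(i)] We have $d \geq 2$.
\item[(ii)] If $i \neq j$, then $F_i \cap F_j = 0$ at a general point of $Y$.
\item[(iii)] For all $\sigma \in \fs$ and all $i$, we have $[\sigma, F_i] \subset F_i$ at a general point of $Y$.
\end{itemize}
Consequently, $\fv_i \cap \fv_j = 0$ and $[\fv_i, \fv_j] = 0$ for $i \neq j$.
\end{lemma}

\begin{proof}
If $d=1$, then $\mu$ is an open embedding, and $\dim M > 0$ because $X \not\cong \BP^n$. The closure in $X$ of the inverse image of a prime divisor of $M$ misses a fiber of $\rho$. This contradicts its ampleness and proves (i).

Suppose that (ii) fails. Then through a general point $y$ there is a germ of a curve tangent to both foliations. So the intersection of the compact fibers of $\rho_i$ and $\rho_j$ through $y$ contains an irreducible projective curve through $y$. On this curve, $F_j$ is ample and $f^*TX/F_i$ is trivial. Hence $F_j \subset F_i$ along the curve, contradicting Definition \ref{d.web} (iii).

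The image of $\sigma$ in $\rho_i^*TM$ is constant on each connected component of each fiber of $\rho_i$, because these are compact. Thus $\sigma$ projects locally to a vector field on $M$, which gives (iii). Finally, (iii) shows that the bracket of an element of $\fv_i$ with an element of $\fv_j$ has values in $F_i \cap F_j$.
\end{proof}

\begin{lemma}\label{l.horizontal}
Let $D \subset Y$ be a prime divisor.
\begin{itemize}
\item[(i)] $D$ is $i$-horizontal for at least one $i$.
\item[(ii)] If $D$ is $i$-horizontal, then any element of $\fs$ vanishing on $D$ belongs to $\fv_i$. In particular, $(g-1)\fs \subset \fv_i$ for all $g \in I_D$.
\item[(iii)] If $D$ is not $j$-horizontal, then the elements of $\fv_j$ are logarithmic along $D$.
\end{itemize}
\end{lemma}

\begin{proof}
The ample divisor $f(D)$ meets the image of every fiber of $\rho$. So some component of $f^{-1}(f(D))$ is $1$-horizontal. These components are conjugate under $G$, which proves (i).

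Let $Y_i \to M_i \to M$ be the Stein factorization of $\rho_i$. The image of $\sigma \in \fs$ in $\rho_i^*TM$ is the pull-back of a section on the irreducible variety $M_i$. An $i$-horizontal divisor dominates $M_i$. Hence this section is zero if $\sigma$ vanishes on $D$. Together with Lemma \ref{l.inertia} (ii), this proves (ii).

In (iii), there is a nonzero function $h \in \rho_j^*\C(M)$ whose order $\nu$ along $D$ is nonzero. Otherwise the local ring of $D$ would contain $\rho_j^*\C(M)$, and by the valuative criterion for the proper map $\rho_j$, the generic point of $D$ would lie in $Y_j$ over the generic point of $M$. At a general point of $D$, write $h = s^{\nu}h_0$ with a unit $h_0$. For $\sigma \in \fv_j$, written as in (\ref{e.log}), we have
$$0 = \frac{\sigma(h)}{h} = b_1\Big(\nu + \frac{s}{h_0}\frac{\p h_0}{\p s}\Big) + \sum_{l=2}^n \frac{b_l}{h_0}\frac{\p h_0}{\p u_l}.$$
The coefficient of $b_1$ is a unit, so $b_1$ is holomorphic.
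\end{proof}

By the choice of $Y$ and Lemma \ref{l.horizontal}, some $\fv_i$ is nonzero. Thus $\fv_1, \ldots, \fv_d$ are distinct subspaces of the same positive dimension. The kernel $N$ of the action of $G$ on $\fv$ therefore fixes every index, so all the morphisms $\pi_i$ and all elements of $\fv$ descend to $Y/N$. Replacing $Y$ by $Y/N$, we assume from now on that
\begin{equation}\label{e.faithful}
\fv_i \neq 0 \mbox{ for all $i$, and $G$ acts faithfully on } \fv.
\end{equation}
Lemmas \ref{l.web} and \ref{l.horizontal} remain valid, as their proofs apply to any Galois cover dominating $\overline{U}$. Since $d \geq 2$, the group $G$ is nontrivial and $B \neq \emptyset$.

\begin{proposition}\label{p.abelian}
\begin{itemize}
\item[(i)] The elements of $\fv$ are logarithmic along all ramification divisors, and they form an abelian Lie algebra of holomorphic vector fields on $Y$.
\item[(ii)] Let $D$ be an $i$-horizontal ramification divisor and let $1 \neq g \in I_D$. Then $g - 1: \fv_j \to \fv_i$ is bijective for some $j \neq i$, and $g$ fixes no nonzero element of $\fv_i$.
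\item[(iii)] For $D$ as in (ii) and $\sigma \in \fv_i$, all the coefficients $b_1, \ldots, b_n$ in (\ref{e.log}) vanish on $D$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $D$ be $i$-horizontal and let $g \in I_D$. From $(g-1)\fs \subset \fv_i$ we get $g\fv_i = \fv_i$, so $g(i) = i$. For an index $j \neq i$, there are two possibilities.
\begin{itemize}
\item[(a)] If $g(j) = j$, then $(g-1)\fv_j \subset \fv_i \cap \fv_j = 0$.
\item[(b)] If $g(j) \neq j$, then the kernel of $g-1: \fv_j \to \fv_i$ lies in $\fv_j \cap \fv_{g(j)} = 0$. This map is then bijective, and $\fv_i \subset \fv_j + \fv_{g(j)}$, where $j$ and $g(j)$ are both different from $i$.
\end{itemize}
The inertia groups generate $G$, which is transitive on $d \geq 2$ indices. So case (b) occurs for some $D$, $g$ and $j$. By transitivity again,
\begin{equation}\label{e.relation}
\fv = \sum_{j \neq i} \fv_j \quad \mbox{ for every } i.
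\end{equation}
Together with Lemma \ref{l.web}, this gives $[\fv_i, \fv] = 0$ for every $i$. Thus $\fv$ is abelian.

Now let $D$ be an $i$-horizontal ramification divisor and let $1 \neq g \in I_D$. If $D$ were also $j$-horizontal for some $j \neq i$, then $(g-1)\fv \subset \fv_i \cap \fv_j = 0$, contradicting (\ref{e.faithful}). Hence Lemma \ref{l.horizontal} (iii) and (\ref{e.relation}) show that all elements of $\fv$ are logarithmic along $D$. They are therefore regular vector fields in codimension 1, and regular on $Y$ by normality. This proves (i).

If case (a) held for all $j \neq i$, then $g$ would act trivially on $\fv$ by (\ref{e.relation}). So case (b) holds for some $j$, and $\fv_i = (g-1)\fv$. As $g$ has finite order, the image and the kernel of $g-1$ on $\fv$ intersect trivially. This proves (ii).

For (iii), write $\sigma = g\sigma' - \sigma'$ with $\sigma' \in \fv$. The frame used in (\ref{e.log}) is $g$-invariant, the coefficients of $\sigma'$ are holomorphic, and $g$ fixes $D$ pointwise. So the coefficients of $\sigma$ vanish on $D$.
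\end{proof}

\begin{proposition}\label{p.plane}
Let $R$ be an irreducible component of $B$ with ramification index $m \geq 2$. There are linearly independent elements $\eta, \xi_0 \in \fv$, a primitive $m$-th root of unity $\zeta$ and distinct indices $i_0, \ldots, i_m$ such that
$$\xi_0 \in \fv_{i_0} \quad \mbox{ and } \quad \xi_a := \eta + \zeta^a\xi_0 \in \fv_{i_a} \ \mbox{ for } 1 \leq a \leq m.$$
At a general point of $Y$, the vector $\eta$ lies in none of $F_{i_0}, \ldots, F_{i_m}$.
\end{proposition}

\begin{proof}
Take a prime divisor $D$ over $R$, an index $i_0$ for which it is horizontal, and a generator $g$ of $I_D$. Let $\xi_0 \in \fv_{i_0}$ be an eigenvector of $g$. Its eigenvalue $\zeta$ has order $m$, by Proposition \ref{p.abelian} (ii) applied to the powers of $g$. By the same proposition, there are $j \neq i_0$ and $0 \neq \xi \in \fv_j$ with $(g-1)\xi = (\zeta - 1)\xi_0$. Then $\eta := \xi - \xi_0$ is fixed by $g$ and is independent of $\xi_0$. Moreover,
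$$\eta + \zeta^a\xi_0 = g^a\xi \in \fv_{g^a(j)}.$$
Put $i_a := g^a(j)$ for $1 \leq a \leq m$. Any two of $\xi_0, \ldots, \xi_m$ span the plane $\C\xi_0 + \C\xi$, which is not contained in any one $\fv_i$. Hence the indices are distinct. Finally, if $\eta$ had values in $F_{i_a}$, then so would the whole plane, since $\eta$ and $\xi_a$ span it.
\end{proof}

\begin{remark}\label{r.AP}
The commuting vector fields $\eta$ and $\xi_0$ span a foliation of $Y$ by surfaces and form an absolute parallelism on its general leaves. The web cuts out $m+1 \geq 3$ families of curves on such a leaf. In the affine coordinates of the parallelism, each family consists of parallel straight lines. Thus the flat connection defined by the parallelism is the canonical connection of the planar web formed by any three of these families.
\end{remark}

\section{Lines arising from the parallel vector fields}\label{s.lines}

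In this section, we determine the integral curves of the elements of $\fv_i$. Fix an irreducible component $R$ of $B$ with ramification index $m$. Let $\delta \geq 1$ be the degree of $\mu^*R$ on a line in a fiber of $\rho$. By Proposition \ref{p.abelian} (i), each $\tau \in \fv$ generates a one-parameter subgroup $\exp(t\tau)$ of $\Aut_o(Y)$.

\begin{proposition}\label{p.lines}
Let $0 \neq \tau \in \fv_i$.
\begin{itemize}
\item[(i)] For general $y \in Y$, the orbit map $t \mapsto \exp(t\tau)y$ extends to a morphism $\BP^1 \to Y_i$ whose composition with $\pi_i$ is an isomorphism onto a line in a fiber of $\rho$.
\item[(ii)] The flow of $\tau$ is an algebraic action of the additive group. In particular,
$$e_{\tau}(y) := \lim_{t \to \infty} \exp(t\tau)y$$
defines a rational map $e_{\tau}: Y \dashrightarrow Y$.
\item[(iii)] We have $\delta \leq m$. If $\delta = m$, then $k \geq 2$ and the rational map $e_{\tau}$ is constant on each irreducible component of a general fiber of $\rho_i$.
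\end{itemize}
\end{proposition}

\begin{proof}
Let $P = \BP V$ be a general fiber of $\rho$, where $\dim V = k+1$. The divisors $\mu^*B|_P$ and $\mu^*R|_P$ are reduced. Let $Q$ and $q$ be their homogeneous equations, so that $q$ divides $Q$ and $\deg q = \delta$. Let $\widetilde{P}$ be an irreducible component of $\pi_i^{-1}(P)$. Since $P$ is general, $\widetilde{P}$ is normal and $\tau$ is not identically zero on it. The finite surjective map $\widetilde{P} \to P$ is \'etale outside the inverse image $Z \subset \widetilde{P}$ of $\{Q=0\}$. We write $\sO(1)$ also for the pull-back of $\sO_P(1)$.

By generic smoothness, a general point of any component of $Z$ is a point where $\widetilde{P}$ meets an $i$-horizontal ramification divisor transversally, and where the coordinates of Definition \ref{d.cover} (ii) exist.

\medskip
{\em Step 1. Lifting $\tau$ to $V$.} The restriction of $\tau$ to $\widetilde{P}$ is a section of the pull-back of $TP$. On $\widetilde{P} \setminus Z$, it has a unique lift $\widehat{\tau}$ to $V \otimes \sO(1)$ in the Euler sequence such that $\rd Q(\widehat{\tau}) = 0$. In an affine chart $x = (1, x_1, \ldots, x_k)$, this lift is
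$$\widehat{\tau} = (0, \tau(x_1), \ldots, \tau(x_k)) - \frac{\tau(Q(x))}{(\deg Q)\, Q(x)}\, x.$$
By Proposition \ref{p.abelian} (iii), both terms are holomorphic at the general points of $Z$ and vanish there. By normality, $\widehat{\tau}$ extends to a holomorphic section of $V \otimes \sO(1)$ on $\widetilde{P}$, and it vanishes on all of $Z$.

\medskip
{\em Step 2. The section $\widehat{\tau}$ has values in $\Lambda \otimes \sO(1)$, where $\Lambda := \{v \in V \mid \p_vQ = 0\}$.} Take $y \in \widetilde{P} \setminus Z$ and a line $\ell \subset P$ through $\pi_i(y)$. The kernel $A$ of
$$\rd Q: V \otimes \sO_{\ell}(1) \longrightarrow \sO_{\ell}(\deg Q)$$
is a subbundle whose summands have degree at most 1. Its positive part is $A^+ = \Lambda_{\ell} \otimes \sO_{\ell}(1)$, where $\Lambda_{\ell}$ consists of the vectors $v$ such that $\p_vQ$ vanishes on $\ell$. Choose an irreducible curve in $\widetilde{P}$ through $y$ lying over $\ell$. On its normalization, $\widehat{\tau}$ is a section of the pull-back of $A$, and it has a zero because the curve meets $Z$. All summands of $A/A^+$ have degree at most 0, so the image of $\widehat{\tau}$ in the pull-back of $A/A^+$ vanishes. Thus $\widehat{\tau}(y) \in \Lambda_{\ell} \otimes \sO(1)_y$ for every line $\ell$ through $\pi_i(y)$. The intersection of these spaces $\Lambda_{\ell}$ is $\Lambda$.

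\medskip
{\em Step 3. The integral curves.} Take $y \in \widetilde{P} \setminus Z$ with $\tau(y) \neq 0$, and a vector $x \in V$ representing $\pi_i(y)$. Regard $\widehat{\tau}$ as a homomorphism $\sO(-1) \to \Lambda \otimes \sO$ and put $v := \widehat{\tau}(y)(x) \neq 0$. From $\p_vQ = 0$ we obtain
$$Q(x+tv) = Q(x) \neq 0 \ \mbox{ for all } t \in \C, \qquad Q(v) = 0.$$
So $t \mapsto [x+tv]$ parametrizes an affine line in $P \setminus \{Q=0\}$. It lifts to a holomorphic map $t \mapsto y(t) \in \widetilde{P} \setminus Z$ with $y(0) = y$. As $\widetilde{P} \to P$ is finite, the lift extends to a morphism on $\BP^1$, and $y(\infty) \in Z$ lies over $[v]$.

Since $\widehat{\tau}$ vanishes at $y(\infty)$, the entire $V$-valued function
$$t \longmapsto \widehat{\tau}(y(t))(x+tv)$$
is $o(|t|)$ at infinity. By Liouville's theorem, it is the constant $v$. This says that $y(t)$ is an integral curve of $\tau$, which proves (i).

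For (ii), choose finitely many points $y_1, \ldots, y_r$ at which (i) holds and whose common stabilizer in the algebraic group $\Aut_o(Y)$ is trivial. The orbit map $\Aut_o(Y) \to Y^r$ is a locally closed embedding. Its composition with $t \mapsto \exp(t\tau)$ is algebraic by (i). Hence $t \mapsto \exp(t\tau)$ is algebraic.

\medskip
{\em Step 4. The degree bound.} The pull-back of $q$ to $\widetilde{P}$ vanishes to order $m$ along each component of its zero set, and $\widehat{\tau}$ vanishes on this set. Therefore, for each $\lambda \in V^*$, the quotient $\lambda(\widehat{\tau})^m/q$ is a holomorphic section of $\sO(m-\delta)$ on $\widetilde{P}$. One of these sections is nonzero, so $\delta \leq m$.

Suppose that $\delta = m$. Then all these quotients are constant, so the point $[v] \in P$ of Step 3 does not depend on $y \in \widetilde{P}$. Thus $e_{\tau}$ takes only finitely many values on a dense open subset of $\widetilde{P}$, and it is constant there. Finally, $\Lambda \neq 0$ by Step 2. If $k=1$, the reduced binary form $Q$ would then be linear, giving $\delta = 1 < m$. So $k \geq 2$.
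\end{proof}

\section{Proof of Theorem \ref{t.main}}\label{s.proof}

We keep the assumption (\ref{e.assume}) and the notation $R, m, \delta$ of Section \ref{s.lines}. Take $\eta, \xi_0, \ldots, \xi_m$ as in Proposition \ref{p.plane}. By Propositions \ref{p.abelian} (i) and \ref{p.lines} (ii), the vector group
$$\Pi := \C\xi_0 + \C\xi_1 = \C\eta + \C\xi_0$$
acts algebraically on $Y$. In particular, $e_{\eta}(y) := \lim_{t \to \infty}\exp(t\eta)y$ defines a rational map. The last step is to describe the orbits of $\Pi$ at infinity.

\begin{proposition}\label{p.infinity}
We have $\delta = m$. For general $y \in Y$, the morphism $\BP^1 \to Y$ given by $t \mapsto \exp(t\eta)y$ has degree $m+1$ with respect to $f^*R$, and
\begin{equation}\label{e.endpoint}
e_{\eta}(y) = \lim_{t \to \infty} \exp(t\eta)\, e_{\xi_a}(y) \quad \mbox{ for } 1 \leq a \leq m.
\end{equation}
\end{proposition}

\begin{proof}
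Compactify $\Pi$ to $\BP^2$ and let $S$ be the blow-up of the $m+1$ points at infinity given by $\xi_0, \ldots, \xi_m$. Let $E_0, \ldots, E_m \subset S$ be the exceptional curves and let $L \subset S$ be the strict transform of the line at infinity. The orbit map $\xi \mapsto \exp(\xi)y$ gives a rational map $\phi: S \dashrightarrow Y$. Choose a sequence of blow-ups $S' \to S$ with centers outside $\Pi$ that resolves it to a morphism $\phi': S' \to Y$. Put $H := \phi'^*f^*R$. Since $f^*R$ is an ample Cartier divisor, $H$ has degree 0 on the irreducible curves contracted by $\phi'$ and degree at least 1 on all the others.

Let $C_a \subset S$ be the closure of a general affine line in $\Pi$ with direction $\xi_a$. It avoids the centers of $S' \to S$. By Proposition \ref{p.lines} (i), we have $H \cdot C_a = \delta$, and $\phi(C_a)$ lies in a fiber of $\rho_{i_a}$. This fiber varies with $C_a$, because $\eta(y) \notin F_{i_a}$. Hence the point $\phi(C_a \cap E_a)$ varies too, and the strict transform $E'_a \subset S'$ of $E_a$ is not contracted by $\phi'$.

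The curve $C_0$ is linearly equivalent to $\Phi := L + E_1 + \cdots + E_m$. If $\Phi'$ is the total transform of $\Phi$ in $S'$, then
$$\delta = H \cdot \Phi' \geq \sum_{a=1}^m H \cdot E'_a \geq m.$$
By Proposition \ref{p.lines} (iii), equality holds throughout. Thus $\delta = m$, we have $H \cdot E'_a = 1$ for $1 \leq a \leq m$, and every other component of $\Phi'$ is contracted by $\phi'$. In particular, all fibers of $S' \to S$ over points of $\Phi$ are contracted. So $\phi$ is regular in a neighborhood of $\Phi$, and it sends $L$ to a single point.

The closure $\Gamma \subset S$ of the line $\C\eta$ meets $L$ at its point at infinity. Hence $\phi(L) = e_{\eta}(y)$. Moreover, $\Gamma$ is linearly equivalent to $C_1 + E_1$, and $\phi$ is regular along these three curves. So the degree of $\phi|_{\Gamma}$ with respect to $f^*R$ is $\delta + 1 = m+1$.

Finally, let $1 \leq a \leq m$. The closure of the affine line $t\eta + \C\xi_a$ meets $E_a$ at a point which $\phi$ sends to $\exp(t\eta)e_{\xi_a}(y)$. As $t \to \infty$, this point of $E_a$ tends to $E_a \cap L$. This proves (\ref{e.endpoint}).
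\end{proof}

\begin{proof}[Proof of Theorem \ref{t.main}]
Suppose that (\ref{e.assume}) holds. By Proposition \ref{p.infinity}, we have $\delta = m$. Then Proposition \ref{p.lines} (iii) shows that $k \geq 2$ and that $e_{\xi_a}$ is constant along the general leaves of $F_{i_a}$. Since $m \geq 2$, we can apply (\ref{e.endpoint}) with $a = 1$ and $a = 2$. It follows that $e_{\eta}$ is constant along the general leaves of both $F_{i_1}$ and $F_{i_2}$.

The rational map
$$\Psi: Y \times \BP^1 \dashrightarrow X, \qquad \Psi(y,t) = f(\exp(t\eta)y),$$
has indeterminacy in codimension at least 2. So it is regular on $Y^o \times \BP^1$ for a dense Zariski-open subset $Y^o \subset Y \setminus f^{-1}(B)$. Fix a general point $y \in Y^o$ and put $\gamma := \Psi(y, \cdot): \BP^1 \to X$. Differentiating $\Psi$ in the first variable gives a homomorphism of vector bundles of rank $n$ on $\BP^1$,
$$\theta: T_yY \otimes \sO \longrightarrow \gamma^*TX,$$
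which is an isomorphism at $t=0$.

Since $\Psi(\cdot, \infty) = f \circ e_{\eta}$, the section $\theta(w)$ vanishes at $\infty$ for every $w$ in $(F_{i_1})_y + (F_{i_2})_y$. This subspace has dimension $2k$ by Lemma \ref{l.web} (ii). It contains the nonzero vector $\eta(y)$, because $\xi_1$ and $\xi_2$ span $\Pi$. The corresponding section $\theta(\eta(y)) = \rd\gamma(\p/\p t)$ vanishes to order at least 2 at $\infty$. Therefore $\det\theta$ vanishes there to order at least $2k+1$, and
\begin{equation}\label{e.lower}
\deg \gamma^*TX \geq 2k+1.
\end{equation}

On the other hand, on a line in a fiber of $\rho$, the pull-backs of $-K_X$ and $R$ have degrees $k+1$ and $\delta = m$. As $X$ has Picard number 1, the class $-K_X$ is numerically equivalent to $\frac{k+1}{m}R$. Proposition \ref{p.infinity} then gives
\begin{equation}\label{e.upper}
\deg \gamma^*TX = \frac{(k+1)(m+1)}{m} \leq \frac{3}{2}(k+1).
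\end{equation}
From (\ref{e.lower}) and (\ref{e.upper}) we obtain $k \leq 1$, a contradiction. Thus $X$ has the descent property if $X \not\cong \BP^n$.

It remains to deduce target rigidity. Given a family $f_t$ as in Definition \ref{d.TR}, the descent property gives a unique $v_t \in H^0(X,TX)$ with $\p f_t/\p t = f_t^*v_t$. Locally in $t$, the vector field $v_t$ is determined by evaluating this equation at finitely many points of $Y$, so it depends holomorphically on $t$. Let $g_t \in \Aut_o(X)$ be the solution on $\Delta$ of $\p g_t/\p t = v_t \circ g_t$ with $g_0 = {\rm Id}_X$. Then $g_t^{-1} \circ f_t$ is independent of $t$, that is, $f_t = g_t \circ f_0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c.Hom}]
A morphism $h: Y \to X$ is surjective exactly when $(h^*K_X)^n$ is not numerically trivial. So every point $h$ of the connected component of ${\rm Hom}(Y,X)$ containing $f$ is surjective, and $\Aut_o(X)$ acts freely on this component. The Zariski tangent space at $h$ is $H^0(Y,h^*TX)$, which has dimension $\dim \Aut_o(X)$ by Theorem \ref{t.main}. Hence the component is smooth and every orbit in it is open. It is therefore a single orbit, which proves (i).

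If a connected algebraic group $H$ acts on $Y$, then $h \mapsto f \circ h$ maps $H$ into this component. By (i), there is a unique morphism $\chi: H \to \Aut_o(X)$ with $f \circ h = \chi(h) \circ f$. It is a homomorphism because $f$ is surjective. This proves (ii).
\end{proof}

\end{document}
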